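\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\one}{\mathbf 1}

\title[The Two Weight Theorem by Subharmonicity]
{The Two Weight Theorem for the Hilbert Transform:\\ A Proof by Subharmonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For two measures $\sigma$ and $w$ on the line with no atom in common, the
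Hilbert transform $H(\sigma\,\cdot)$ is bounded from $L^2(\sigma)$ to $L^2(w)$
exactly when the Poisson $A_2$ condition and the two interval testing conditions
hold. This is the theorem of Lacey--Sawyer--Shen--Uriarte-Tuero and Lacey. We
give a short, self-contained proof in two steps. First, Hardy's inequality turns
the hypotheses into testing conditions on Cauchy kernels. Second, these
conditions make one explicit function on the upper half plane subharmonic, and
the maximum principle yields the norm inequality. No dyadic grids, stopping
times or energy estimates are used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{weight} we mean a non-zero, locally finite, positive Borel measure on
$\R$. The truncated Hilbert transforms of a signed measure $\nu$ are
\[
H_{\epsilon,\delta}\nu(x):=\int_{\epsilon<|x-y|<\delta}\frac{\nu(dy)}{y-x},
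\qquad 0<\epsilon<\delta .
\]
For weights $\sigma$ and $w$, let $\mathscr N\in[0,\infty]$ be the least
constant in the \emph{two weight inequality}
\begin{equation}\label{e:N}
\|H_{\epsilon,\delta}(f\sigma)\|_w\le \mathscr N\|f\|_\sigma ,
\qquad f\in L^2(\sigma),\quad 0<\epsilon<\delta ,
\end{equation}
where $\|\cdot\|_\sigma$ is the norm of $L^2(\sigma)$. Our purpose is to give a
short proof of the theorem that decides when $\mathscr N$ is finite. For a
bounded interval $I$, put
\[
P(\sigma,I):=\int_\R\frac{|I|}{|I|^2+\operatorname{dist}(x,I)^2}\,\sigma(dx).
\]

\begin{theorem}\label{t:main}
Suppose that the weights $\sigma$ and $w$ have no point mass in common. Let
$\mathscr A_2$ and $\mathscr T$ be the least constants such that, for all
bounded intervals $I$ and all $0<\epsilon<\delta$,
\begin{gather}
P(\sigma,I)P(w,I)\le\mathscr A_2, \label{e:A2}\\
\int_I|H_{\epsilon,\delta}(\one_I\sigma)|^2\,dw\le\mathscr T^2\sigma(I),\qquad
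\int_I|H_{\epsilon,\delta}(\one_Iw)|^2\,d\sigma\le\mathscr T^2w(I).
\label{e:T}
\end{gather}
Then $\mathscr N\approx\mathscr H:=\mathscr A_2^{1/2}+\mathscr T$, with absolute
implied constants. In particular, $\mathscr N$ is finite if and only if
$\mathscr A_2$ and $\mathscr T$ are.
\end{theorem}

The truncated kernels are bounded, so by dominated convergence it does not
matter whether the intervals are open, closed or half-open.

The statement was conjectured by Nazarov--Treil--Volberg \cite{NTV,V}, and proved
by Lacey--Sawyer--Shen--Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}. That proof
uses random dyadic grids, corona decompositions, the energy and functional energy
inequalities, and a recursive estimate for the stopping form. Hyt\"onen \cite{H}
extended the theorem to weights with common point masses, and Sawyer \cite{S}
gave another proof. Recently Li--Shen--Volberg--Wick \cite{LSVW} replaced energy
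by weighted polynomial projections on a dyadic tree, and obtained the
corresponding theorem for the Riesz transforms; see \cite{LSSW} for $L^p$. We
prove Theorem~\ref{t:main} in full, but not these extensions.

The proof below does not decompose $f$ at all. In \S\ref{s:poisson} we pass from
intervals to Cauchy kernels, and in \S\ref{s:form} we compute a Laplacian. Only
textbook facts are assumed: weak compactness in Hilbert space, and the Poisson
formula and maximum principle in a half plane.

The closest methods are those of Nazarov--Treil \cite{NT} and Petermichl--Wittwer
\cite{PW}, who prove the \emph{one} weight theorem by applying Green's formula to
functions of Poisson extensions, and of Treil \cite{T}, who bounds Hankel
operators from their action on reproducing kernels by means of Uchiyama's lemma.
We borrow that strategy. The ingredient that we believe to be new is the
correction term $\lambda uv$ in \eqref{e:B}, together with the identity
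\eqref{e:key} that it produces.

\section{The Poisson Estimate}\label{s:poisson}

We have $\mathscr T\le\mathscr N$, since the adjoint of
$H_{\epsilon,\delta}(\sigma\,\cdot)$ is $-H_{\epsilon,\delta}(w\,\cdot)$. It
remains to prove $\mathscr A_2\lesssim\mathscr N^2$ and
$\mathscr N\lesssim\mathscr H$. Restricting both weights to $(-R,R)$ increases
none of $\mathscr N$, $\mathscr A_2$, $\mathscr T$. As $R\to\infty$, the first
two of the restricted constants tend to $\mathscr N$ and $\mathscr A_2$, by
Fatou's lemma and monotone convergence. So \emph{we assume from now on that both
weights have compact support.}

For a finite real measure $\nu$, and $z=x+it$ with $t>0$, write
\[
\sC\nu(z):=\int\frac{\nu(dy)}{y-z}=\sQ\nu(z)+i\,\sP\nu(z),
\qquad\text{so that}\qquad
\sP\nu(z)=\int\frac{t\,\nu(dy)}{|y-z|^2}.
\]
Throughout,
\[
\sC\sigma=\tilde a+ia,\qquad \sC w=\tilde b+ib ,
\]
so $a=\sP\sigma$ and $b=\sP w$ are positive harmonic functions. If $I$ has center
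$x$ and length $t$, then $a(z)\le P(\sigma,I)\le2a(z)$, and likewise for $w$.
Hence
\begin{equation}\label{e:ab}
\sup ab\le\mathscr A_2\le4\sup ab .
\end{equation}
The absence of common point masses is used only through the fact that the
diagonal of $\R^2$ is a null set for $\sigma\times w$.

The necessity of \eqref{e:A2} follows by a variant of the rank one argument in
\cite[\S3]{NTV}. Fix $z$, with $t=\operatorname{Im}z>0$, and let
$\kappa(y)=(y-z)^{-1}$. Since
$\operatorname{Im}\bigl[\kappa(y)\overline{\kappa(x)}\bigr]
=t(x-y)|\kappa(x)\kappa(y)|^2$, we have
\[
-\operatorname{Im}\int H_{\epsilon,\delta}(\kappa\sigma)\,\bar\kappa\,dw
=t\iint_{\epsilon<|x-y|<\delta}|\kappa(x)\kappa(y)|^2\,\sigma(dy)\,w(dx).
\]
The left side is at most
$\mathscr N\|\kappa\|_\sigma\|\kappa\|_w=\mathscr N\sqrt{a(z)b(z)}/t$. The right
side tends to $a(z)b(z)/t$ as $\epsilon\to0$ and $\delta\to\infty$. Thus
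$ab\le\mathscr N^2$, and $\mathscr A_2\le4\mathscr N^2$.

\smallskip

We turn to sufficiency, and assume $\mathscr H<\infty$. Write $H_\epsilon$ for
$H_{\epsilon,\infty}$; by compactness of the supports, \eqref{e:T} holds for
$H_\epsilon$ too. Testing on an interval that contains both supports shows that
$H_\epsilon\sigma$ is bounded in $L^2(w)$, and $H_\epsilon w$ in $L^2(\sigma)$.
Fix a sequence $\epsilon_n\to0$ along which
\[
H_{\epsilon_n}\sigma\to\alpha\ \text{ weakly in }L^2(w),\qquad
H_{\epsilon_n}w\to\beta\ \text{ weakly in }L^2(\sigma).
\]

\begin{definition}\label{d:K}
Let $\mathscr K$ be the least constant such that the \emph{Poisson estimate}
\begin{equation}\label{e:K}
\sP\bigl(|\alpha-\sC\sigma(z)|^2w\bigr)(z)\le\mathscr K^2a(z),\qquad
\sP\bigl(|\beta-\sC w(z)|^2\sigma\bigr)(z)\le\mathscr K^2b(z)
\end{equation}
holds at every point $z$ of the upper half plane.
\end{definition}

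Formally, $H(\kappa\sigma)=\kappa\cdot(H\sigma-\sC\sigma(z))$, which explains the
definition: \eqref{e:K} is the norm inequality and its dual, tested on Cauchy
kernels. Theorem~\ref{t:main} is a consequence of the next two results.

\begin{proposition}\label{p:K}
We have $\mathscr K\lesssim\mathscr H$.
\end{proposition}

\begin{theorem}\label{t:K}
We have $\mathscr N\le16\,\mathscr K$.
\end{theorem}

The Theorem is proved in \S\ref{s:form}. For the Proposition, fix $z$, with
$t=\operatorname{Im}z>0$, and put $\rho(y):=|y-z|$. The tails are controlled by
the following form of Hardy's inequality, which is due to Muckenhoupt \cite{M};
compare \cite[Lemma 2.2]{LSVW}.

\begin{lemma}\label{l:hardy}
We have $\|Sf\|_w\le8\mathscr A_2^{1/2}\|f\|_\sigma$, where
\[
Sf(x):=\int\frac{f(y)}{\max\{\rho(x),\rho(y)\}}\,\sigma(dy).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:K}]
For $j\ge1$, let $I_j$ be the interval $\{\rho<2^jt\}$. The sets
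$E_j:=\{2^{j-1}t\le\rho<2^jt\}$, $j\ge1$, partition $\R$. Let $x\in E_j$ and
$\epsilon<t$. If $y\in I_{j+1}$, then $\rho(y)\le4\rho(x)$. If $y\notin I_{j+1}$,
then $\rho(y)\ge2\rho(x)$, whence $|y-x|\ge\rho(y)/2>\epsilon$. Therefore
\begin{multline*}
H_\epsilon\sigma(x)-\sC\sigma(z)=H_\epsilon(\one_{I_{j+1}}\sigma)(x)\\
-\int_{I_{j+1}}\frac{\sigma(dy)}{y-z}
+\int_{\R\setminus I_{j+1}}\frac{x-z}{(y-x)(y-z)}\,\sigma(dy),
\end{multline*}
and the two integrals together are at most $4\rho(x)\,S(1/\rho)(x)$ in absolute
value. By \eqref{e:T} and Lemma~\ref{l:hardy},
\begin{align*}
\int\frac{|H_\epsilon\sigma-\sC\sigma(z)|^2}{\rho^2}\,dw
&\lesssim\mathscr T^2\sum_{j\ge1}\frac{\sigma(I_{j+1})}{(2^jt)^2}
+\|S(1/\rho)\|_w^2
\lesssim\mathscr H^2\int\frac{d\sigma}{\rho^2}.
\end{align*}
Multiply by $t$, and let $\epsilon=\epsilon_n\to0$. The norm is weakly lower
semicontinuous, so we obtain the first half of \eqref{e:K} with constant
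$\lesssim\mathscr H$. The second half is symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:hardy}]
For $r>0$, set $m(r):=\sigma(\{\rho\le r\})$ and
$n(r):=\int_{\rho\ge r}\rho^{-2}\,dw$. At the point $z'=\operatorname{Re}z+ir$ we
have $|y-z'|^2\le2\max\{\rho(y),r\}^2$, so $a(z')\ge m(r)/(2r)$ and
$b(z')\ge r\,n(r)/2$. By \eqref{e:ab}, $m(r)n(r)\le4\mathscr A_2$. Moreover,
\[
\int_{\rho\le r}\frac{d\sigma}{m(\rho)^{1/2}}\le2m(r)^{1/2},\qquad
\int_{\rho\ge r}\frac{dw}{\rho^2\,n(\rho)^{1/2}}\le2n(r)^{1/2}.
\]
Indeed, $\sigma(\{m(\rho)\le s\})\le s$ for all $s\ge0$, so the first integral is
at most $\int_0^\infty\min\{m(r),\tau^{-2}\}\,d\tau$. The second is treated in the
same way.

Let $f,g\ge0$, and integrate against $\sigma(dy)\,w(dx)$ over
$D:=\{\rho(y)\le\rho(x)\}$. By Cauchy--Schwarz and the bounds just proved,
\begin{align*}
\Bigl[\iint_D\frac{f(y)g(x)}{\rho(x)}\Bigr]^2
&\le\iint_D\frac{f(y)^2\,m(\rho(y))^{1/2}}{\rho(x)^2\,n(\rho(x))^{1/2}}
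\times\iint_D\frac{g(x)^2\,n(\rho(x))^{1/2}}{m(\rho(y))^{1/2}}\\
&\le16\mathscr A_2\|f\|_\sigma^2\|g\|_w^2 .
\end{align*}
Exchanging the two weights gives the same bound over $\{\rho(x)\le\rho(y)\}$.
\end{proof}

\section{The Conjugate Form}\label{s:form}

In this section we prove Theorem~\ref{t:K}. By \eqref{e:K},
$\mathscr K^2\ge ab>0$. Multiplying both weights by a constant multiplies
$\mathscr N$ and $\mathscr K$ by that constant, so we may assume $\mathscr K=1$.
Fix real functions $f$ and $g$ with $\|f\|_\sigma=\|g\|_w=1$, and put
\[
U:=\sP(f\sigma),\qquad\tilde U:=\sQ(f\sigma),\qquad V:=\sP(gw).
\]
The object to estimate is the \emph{conjugate form}
$\int_\R(\tilde UV)(x+it)\,dx$, which is a smooth truncation of the bilinear form
of the Hilbert transform.

\subsection{Poisson Averages}

Define the averages
\[
u:=\frac Ua,\qquad v:=\frac Vb,\qquad
h:=\frac{\sP(\alpha w)}b,\qquad k:=\frac{\sP(\beta\sigma)}a,
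\]
and the variances
\[
\varphi:=\sP(\alpha^2w)-bh^2,\qquad\psi:=\sP(\beta^2\sigma)-ak^2 .
\]
All of these are smooth functions on the upper half plane. By Cauchy--Schwarz,
$\varphi,\psi\ge0$, and
\begin{equation}\label{e:CS}
au^2+bv^2\le W:=\sP(f^2\sigma)+\sP(g^2w),\qquad\int_\R W(x+it)\,dx=2\pi .
\end{equation}

The functions $h$ and $k$ are linked by a version of the classical product
formula for Hilbert transforms, associated with Tricomi and Cotlar:
\begin{align*}
\sC(\alpha w)(z)+\sC(\beta\sigma)(z)
&=\lim_n\iint_{|x-y|>\epsilon_n}\frac1{y-x}
\Bigl[\frac1{x-z}-\frac1{y-z}\Bigr]\,\sigma(dy)\,w(dx)\\
&=\iint\frac{\sigma(dy)\,w(dx)}{(x-z)(y-z)}=\sC\sigma(z)\,\sC w(z).
\end{align*}
The first equality is weak convergence, and the second is dominated convergence
off the diagonal. Taking imaginary parts gives $bh+ak=b\tilde a+a\tilde b$. So we
can define
\begin{equation}\label{e:lambda}
\lambda:=b(h-\tilde a)=a(\tilde b-k).
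\end{equation}

Expanding the square, the first half of \eqref{e:K} reads
$\varphi+b(h-\tilde a)^2+ba^2\le a$. This inequality and its dual give
\begin{equation}\label{e:bounds}
0\le\varphi\le a,\qquad0\le\psi\le b,\qquad\lambda^2+(ab)^2\le ab .
\end{equation}
In particular $ab\le1$. We make no other use of the Poisson estimate.

\subsection{The Subharmonic Argument}

Theorem~\ref{t:K} rests on the following Lemma.

\begin{lemma}[Subharmonicity Lemma]\label{l:B}
The function
\begin{equation}\label{e:B}
\mathcal B:=\frac{U^2}a+\frac{2U^2}{a+\varphi}
+\frac{V^2}b+\frac{2V^2}{b+\psi}-\lambda uv
\end{equation}
satisfies $0\le\mathcal B\le\frac72W$, and $\mathcal B-\tilde UV$ is subharmonic
on the upper half plane.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:K}]
Fix $t>0$, and let $\Theta:=\mathcal B-\tilde UV$. On the half plane
$\operatorname{Im}z\ge t$, each of $W,\tilde U,V$ is $O((1+|z|)^{-1})$. So
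$\Theta$ is bounded there, and it is integrable on the boundary line. A bounded
subharmonic function, continuous up to the boundary, is at most the Poisson
integral of its boundary values. Thus, for $R>0$,
\[
\int_\R\frac{R^2}{x^2+R^2}\,\Theta(x+it)\,dx\ge\pi R\,\Theta(it+iR)
\ge-\pi R\,(\tilde UV)(it+iR).
\]
The right side is $O(1/R)$. Letting $R\to\infty$ shows that
$\int\Theta(x+it)\,dx\ge0$, and so, by \eqref{e:CS},
\[
\int_\R(\tilde UV)(x+it)\,dx\le\int_\R\mathcal B(x+it)\,dx\le7\pi .
\]
Also $ab\le1$ gives $|UV|\le\sqrt{ab}\,|uv|\le W/2$, whence
$\int(UV)(x+it)\,dx\le\pi$.

Put $\epsilon=2t$. Fubini's theorem and the Poisson formula, for the bounded
analytic function $\sC(f\sigma)(\,\cdot+it)$, show that
\[
\int_\R\bigl((\tilde U+iU)V\bigr)(x+it)\,dx
=\pi\int\sC(f\sigma)(x+i\epsilon)\,g(x)\,w(dx).
\]
Since $f$ and $g$ are arbitrary real unit vectors, the kernels
$s/(s^2+\epsilon^2)$ and $\epsilon/(s^2+\epsilon^2)$, where $s=y-x$, define
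operators from $L^2(\sigma)$ to $L^2(w)$ of norm at most $7$ and $1$
respectively. Finally,
\[
\Bigl|\frac{\one_{|s|>\epsilon}}s-\frac s{s^2+\epsilon^2}\Bigr|
\le\frac\epsilon{s^2+\epsilon^2},
\]
and the same is true with $\one_{|s|\ge\epsilon}$. So both of these sharp
truncations have norm at most $8$, for every $\epsilon>0$. The operator in
\eqref{e:N} is a difference of two of them.
\end{proof}

\subsection{Proof of Lemma~\ref{l:B}}

By \eqref{e:bounds}, $|\lambda uv|\le\frac12(au^2+bv^2)$. The sum of the first
four terms of $\mathcal B$ lies between $au^2+bv^2$ and $3(au^2+bv^2)$. With
\eqref{e:CS}, this proves $0\le\mathcal B\le\frac72W$.

The Laplacians all come from one rule. If $p>0$, $q$ and $G$ are smooth, and $pq$
is harmonic, then
\begin{equation}\label{e:rule}
\Delta(qG)=q\,\Delta G+2p\,\nabla q\cdot\nabla(G/p)-q\,(G/p)\,\Delta p .
\end{equation}
To check it, expand $\Delta(qG)$ and substitute
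$p\,\Delta q=-2\nabla p\cdot\nabla q-q\,\Delta p$. The case $G=pq$ says that, for
harmonic $F$,
\begin{equation}\label{e:square}
\Delta(F^2/p)=2p\,|\nabla(F/p)|^2-(F/p)^2\,\Delta p .
\end{equation}

\subsubsection*{The positive terms}
By \eqref{e:square}, $\Delta(U^2/a)=2a|\nabla u|^2$, and
$\Delta\varphi=-\Delta(bh^2)=-2b|\nabla h|^2$. Apply \eqref{e:square} once more,
with $p=a+\varphi\le2a$, to get
\[
\Delta\frac{2U^2}{a+\varphi}\ge\frac{4U^2}{(a+\varphi)^2}\,b|\nabla h|^2
\ge bu^2|\nabla h|^2 .
\]
(This is the usual Bellman function for the Carleson embedding theorem; see
\cite{NTV99}.) The terms containing $V$ are symmetric. Altogether,
\begin{equation}\label{e:positive}
\Delta(\mathcal B+\lambda uv)\ge
2a|\nabla u|^2+2b|\nabla v|^2+bu^2|\nabla h|^2+av^2|\nabla k|^2 .
\end{equation}

\subsubsection*{The corrected product}
Let $\nabla^\perp:=(\partial_t,-\partial_x)$. We claim that
\begin{equation}\label{e:key}
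\tfrac12\Delta(\tilde UV+\lambda uv)
=bu\,\nabla h\cdot\nabla v-av\,\nabla k\cdot\nabla u
+(ab\,\nabla^\perp u+\lambda\nabla u)\cdot\nabla v .
\end{equation}
The Cauchy--Riemann equations say that $\nabla\tilde a=\nabla^\perp a$,
$\nabla\tilde b=\nabla^\perp b$ and $\nabla\tilde U=\nabla^\perp(au)$. Hence
\begin{equation}\label{e:CR}
\nabla\tilde U=a\nabla^\perp u+u\nabla\tilde a,\qquad
\nabla b\cdot\nabla^\perp u=-\nabla\tilde b\cdot\nabla u .
\end{equation}
Write $\tilde UV+\lambda uv=vG$, where $G:=b\tilde U+\lambda u$. The first formula
in \eqref{e:lambda} gives $\Delta\lambda=-2\nabla b\cdot\nabla\tilde a$, because
$bh$ is harmonic. The second gives $\lambda/a=\tilde b-k$. Applying
\eqref{e:rule} to $u\lambda$, with $p=a$, and then using \eqref{e:CR}, we find
\begin{align*}
\tfrac12\Delta G
&=\nabla b\cdot\nabla\tilde U-u\,\nabla b\cdot\nabla\tilde a
+a\,\nabla u\cdot\nabla(\tilde b-k)\\
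&=a\,\nabla b\cdot\nabla^\perp u+a\,\nabla u\cdot\nabla\tilde b
-a\,\nabla u\cdot\nabla k\\
&=-a\,\nabla u\cdot\nabla k .
\end{align*}
Next, $G/b=\tilde U+u(h-\tilde a)$, so by \eqref{e:CR} and \eqref{e:lambda},
\[
b\,\nabla(G/b)=ab\,\nabla^\perp u+bu\,\nabla h+\lambda\nabla u .
\]
By \eqref{e:rule} with $p=b$, we have
$\frac12\Delta(vG)=\frac12v\,\Delta G+b\,\nabla v\cdot\nabla(G/b)$. Inserting the
last two displays proves \eqref{e:key}.

\subsubsection*{Comparison}
The vectors $\nabla u$ and $\nabla^\perp u$ are orthogonal and of equal length.
So \eqref{e:bounds} gives
$|ab\,\nabla^\perp u+\lambda\nabla u|\le\sqrt{ab}\,|\nabla u|$. Apply the
inequality $2XY\le X^2+Y^2$ to each of the three terms in \eqref{e:key}:
\begin{align*}
\Delta(\tilde UV+\lambda uv)
&\le\bigl(bu^2|\nabla h|^2+b|\nabla v|^2\bigr)
+\bigl(av^2|\nabla k|^2+a|\nabla u|^2\bigr)\\
&\qquad+\bigl(a|\nabla u|^2+b|\nabla v|^2\bigr).
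\end{align*}
This is the right side of \eqref{e:positive}. Therefore
$\Delta(\mathcal B-\tilde UV)\ge0$. The Lemma is proved, and with it
Theorem~\ref{t:main}. \qed

\begin{remark}
In the language of dyadic proofs, the three terms of \eqref{e:key} are two
paraproducts and a diagonal term. In \cite{LSSU,L}, averages over intervals leave
behind the interaction of each interval with its exterior, and this is what
functional energy and the stopping form must control. Poisson averages already
include the exterior, and \eqref{e:key} has no remainder.
\end{remark}

\end{document}
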